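# Polynomiality of the generalized Baxter operators for every Weyl group element

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frenkel and Hernandez attached an $X$-series and a generalized Baxter operator to each Weyl group translate $w\omega_i$ of a fundamental weight. They conjectured that, after normalization, both act polynomially on simple finite-dimensional modules over the quantum affine algebra. For general $w$, polynomiality was known only for the eigenvalues of the $X$-series, by a theorem of Neguț. We prove both conjectures for all $w$ and all untwisted types. We also prove that the whole $L$-operator is polynomial, and we find the exact degree of the Baxter operator. As an application we prove the extended $TQ$-relations and the extended $QQ$-system in all untwisted types.

## 1. Statement of results

### 1.1. Notation

We use the conventions of [FH25]. Let $\mathfrak g$ be a simple Lie algebra with Cartan matrix $C_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$ $(i,j\in I)$, Weyl group $W$, weight lattice $P$ and positive root cone $Q_+$. Let $q\in\mathbb C^\times$ not be a root of unity, and put $q_i=q^{d_i}$.

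Let $U=U_q(\widehat{\mathfrak g})$ be the quantum affine algebra of level zero and $B$ its Borel subalgebra. The Drinfeld generators are $x^\pm_{i,n},h_{i,r},k_i^{\pm1}$, and
$$\Delta(e_i)=e_i\otimes1+k_i\otimes e_i,\qquad \Delta(f_i)=f_i\otimes k_i^{-1}+1\otimes f_i .$$
Finite-dimensional $U$-modules are of type 1.

Let $\mathcal M$ be the free abelian group on the prefundamental $\ell$-weights $\Psi_{i,a}$. For $\beta\in P$, the symbol $[\beta]$ denotes the constant $\ell$-weight of weight $\beta$, and also the class of the corresponding one-dimensional $B$-module. For $j\ne i$ let $S_{ij}=\{C_{ij}+1,C_{ij}+3,\dots,-C_{ij}-1\}$, which is empty if $C_{ij}=0$. Put
$$N_{i,a}=\prod_{j\ne i}\prod_{s\in S_{ij}}\Psi_{j,aq_i^s},\qquad \Lambda_{i,a}=\frac{\Psi_{i,aq_i}\Psi_{i,aq_i^{-1}}}{N_{i,a}} .$$
The usual variables of $q$-character theory are
$$Y_{i,a}=[\omega_i]\frac{\Psi_{i,aq_i^{-1}}}{\Psi_{i,aq_i}},\qquad A_{i,a}=[\alpha_i]\frac{\Lambda_{i,aq_i^{-1}}}{\Lambda_{i,aq_i}} .$$
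Chari's braid group action [Ch], as extended in [FH24], is
$$T_j(\Psi_{i,a})=\Psi_{i,a}\Lambda_{i,aq_i}^{-\delta_{ij}},\qquad T_j[\beta]=[s_j\beta].$$
Let $\Omega(\Psi_{i,a})=\Psi_{i,a^{-1}}$. For $\gamma=w\omega_i$, the elements
$$\Phi_{\gamma,a}=T_w(\Psi_{i,a}),\qquad \Psi_{\gamma,a}=\Omega(\Phi_{\gamma,a^{-1}})$$
depend only on $\gamma$ and $a$.

We write $L(\Phi)\in\mathcal O$ and $L'(\Phi)\in\mathcal O^*$ for the simple $B$-modules of highest, respectively lowest, $\ell$-weight $\Phi$ [HJ]. Let $K$ and $K^*$ be the completed Grothendieck rings of the modules in $\mathcal O$ and $\mathcal O^*$ with weights in $P$.

For $M=\prod\Psi_{j,b}^{n_{j,b}}$ put $X_M(z)=\prod X_j(zb)^{n_{j,b}}$. Here the $X_j(z)$ are the power series in the $h_{i,-r}$, with constant term 1, determined by
$$X_{\Lambda_{i,1}}(z)=\exp\sum_{r>0}z^r\frac{h_{i,-r}}{[r]_{q_i}}\qquad(i\in I).\tag{1}$$
The *$X$-series* is $X_\gamma=X_{\Phi_{\gamma,1}}$. For a monomial $m$ in the $Y_{j,a}^{\pm1}$, let $\langle M,m\rangle\in\mathbb C[[z]]$ be the eigenvalue of $X_M(z)$ on the $\ell$-weight $m$. Put $f_{i,m}(z)=\langle\Psi_{i,1},m\rangle$.

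Let $\mathcal R$ be the universal $R$-matrix, and let $\tau_z$ multiply elements of loop degree $n$ by $z^n$. For $H$ in $\mathcal O$ or $\mathcal O^*$ and a finite-dimensional $U$-module $V$, the *$L$-operator* and the *transfer matrix* are
$$\mathcal L_{H,V}(z)=(\tau_z\otimes1)(\mathcal R)\big|_{H\otimes V},\qquad t_H(z,u)=\sum_\beta u^\beta\operatorname{tr}_{H_\beta}\mathcal L_{H,V}(z).$$
Put $v_j=u^{\alpha_j}$. The *generalized Baxter operator* of [FH25] is $t_H$ for $H=L'(\Phi_{\gamma,1})$.

### 1.2. Previous results

Frenkel and Hernandez [FH25] made three conjectures, of increasing strength, about $\gamma=w\omega_i$ and a simple finite-dimensional module $L(m)$.

1. The eigenvalues of $f_{i,m}^{-1}X_\gamma$ are polynomials (Conjecture 6.9). This is equivalent to the extremal monomial property of $q$-characters (Conjecture 4.4).
2. The operator $f_{i,m}^{-1}X_\gamma$ is a polynomial (Conjecture 6.8).
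3. The generalized Baxter operator divided by $f_{i,m}$ is a polynomial (Conjecture 7.19).

For $w=e$ all three were proved in [FH15]. For $w=w_0$, Zhang [Zh] proved (2) and a category $\mathcal O$ analogue of (3). The main theorem of [FH25] is (1) for simple reflections. Neguț [Ne] then proved (1) for all $w$, using quiver varieties. This does not give (2), because the Drinfeld–Cartan generators need not act semisimply.

The extended $TQ$-relations and the extended $QQ$-system for the modules $L(\Psi_{\gamma,a})$ were conjectured in [FH24]; see also [FH25, Conjectures 7.12 and 7.13]. The $TQ$-relations were known for $w=e,s_i,w_0$, and rank two is treated in [FH24]. For simply-laced $\mathfrak g$, Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes [KLLPW] proved the extended $QQ$-system in shifted category $\mathcal O$. That category is compared with the Borel category $\mathcal O$ in [HN]. For other types, [GHL] builds cluster structures from the formal solutions of the system.

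### 1.3. New results

**Theorem A.** *Let $V$ be any finite-dimensional $U$-module and $\mathcal A$ the image of $U$ in $\operatorname{End}V$. For all $w\in W$ and $i\in I$, the series $X_{w\omega_i}(z)$ acts on $V$ as a finite sum $\sum_l a_l(z)X_i(z)b_l(z)$ with $a_l,b_l\in\mathcal A[z]$.*

**Theorem B.** *Let $V$ be a tensor product of simple finite-dimensional $U$-modules, with highest weight $\lambda$ and highest monomial $m$. Let $\gamma=w\omega_i$ and $H=L'(\Phi_{\gamma,1})$.*

1. *$f_{i,m}(z)^{-1}X_\gamma(z)\in\operatorname{End}(V)[z]$.*
2. *$f_{i,m}(z)^{-1}\mathcal L_{H,V}(z)\in\operatorname{End}(H\otimes V)[z]$.*
3. *On each weight space $V_\mu\neq0$, the operator $f_{i,m}(z)^{-1}t_H(z,u)$ is a polynomial in $z$ over $\operatorname{End}(V_\mu)[[v]]$. Its degree is $\langle w\lambda-\mu,\,w\omega_i^\vee\rangle$, and its leading coefficient is invertible.*
4. *Statements 2 and 3 also hold for $H=L(\Psi_{\gamma,1})\in\mathcal O$, with $v^{-1}$ in place of $v$.*

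For the next theorem, let $\mathbf Q_{\gamma,a}$ denote either
$$[L(\Psi_{\gamma,a})]/\chi(L(\Psi_{\gamma,a}))\in K\qquad\text{or}\qquad[L'(\Phi_{\gamma,a})]/\chi(L'(\Phi_{\gamma,a}))\in K^* .$$
Here $\chi$ is the ordinary character, which does not depend on $a$. Let $\pi_w$ be the multiplicative substitution $[\beta]\mapsto[w\beta]$, $\Psi_{j,a}\mapsto\mathbf Q_{w\omega_j,a}$.

**Theorem C.** *The following hold in both $K$ and $K^*$, for all $w,i,a$ and every finite-dimensional $U$-module $E$:*
$$[E]=\pi_w(\chi_q(E)),\tag{TQ}$$
$$\mathbf Q_{w\omega_i,aq_i}\mathbf Q_{ws_i\omega_i,aq_i^{-1}}-[w\alpha_i]\,\mathbf Q_{w\omega_i,aq_i^{-1}}\mathbf Q_{ws_i\omega_i,aq_i}=(1-[w\alpha_i])\prod_{j\neq i}\prod_{s\in S_{ij}}\mathbf Q_{w\omega_j,aq_i^s}.\tag{QQ}$$

Theorem B proves and strengthens Conjectures 6.8 and 7.19 of [FH25]. Its proof does not use Neguț's theorem, which follows from part 1 by taking eigenvalues. Theorem C proves Conjecture 7.12 of [FH25], and hence the equivalent Conjecture 7.13.

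To my knowledge, Theorems A and B are new for general $w$, even for simply-laced $\mathfrak g$. I claim Theorem C as new only in types $B_n,C_n$ $(n\ge3)$ and $F_4$, although the proof is uniform.

## 2. Quoted facts

**(F1) Structure of $B$** ([Be], [HJ], [Da, Prop. 7.1]). Let $U^\pm$ be generated by the $x^\pm_{j,n}$, and let $B^\pm=U^\pm\cap B$. Let $B^0$ be generated by the $k_j^{\pm1}$ and the $h_{j,r}$ with $r>0$. Then $B=B^+B^0B^-$, and $B^+$ is generated by the $x^+_{j,n}$ with $n\geq0$. The loop grading of $B$ is non-negative, and its elements of negative weight have positive loop degree. The element $\Delta(h_{j,\pm1})-h_{j,\pm1}\otimes1-1\otimes h_{j,\pm1}$ is a sum of terms of weight $(-\eta,\eta)$ with $\eta\in Q_+\setminus0$.

**(F2) The $R$-matrix** ([Da], [FH15, §§5, 7]). We have $\mathcal R\Delta=\Delta^{op}\mathcal R$, $(S\otimes S)\mathcal R=\mathcal R$, and $\mathcal R=\mathcal R^+\mathcal R^0\mathcal R^-\mathcal R^\infty$, where:

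- $\mathcal R^\pm-1$ is a sum of terms in $B^\pm\otimes U$ of weight $(\pm\eta,\mp\eta)$ with $\eta\in Q_+\setminus0$.
- $\mathcal R^\infty$ acts on $H_\beta\otimes V_\mu$ by $q^{-(\beta,\mu)}$.
- $\mathcal R^0$ is a series in the $h_{i,r}\otimes h_{j,-r}$. Evaluating the first factor of $(\tau_z\otimes1)\mathcal R^0$ on the $\ell$-weight $[\beta]M$ gives $X_M(z)$.

The map $[H]\mapsto t_H$ is a ring homomorphism compatible with infinite sums. On $V_\mu$ it sends $[\beta]$ to $u^\beta q^{-(\beta,\mu)}$, and $t_H(0,u)=t_{\chi(H)}$. Multiplying all spectral parameters of $H$ by $a$ replaces $z$ by $za$.

**(F3) Grothendieck rings** ([HJ], [FH25, §§2.5, 4.3, 7.3]). The elements of $K^*$ are the sums $\sum c_{\beta,M}[\beta][L'(M)]$ with $M\in\mathcal M$. Here $\beta$ lies in finitely many translates of $Q_+$, and finitely many $M$ occur for each $\beta$. The $q$-character is an injective ring homomorphism.

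Graded duality gives an isomorphism $K^*\to K$, and $L'(\Phi)^*\cong L(\Phi^{-1})$. Put $p=q^{r^\vee h^\vee}$ and $\alpha_{\bar j}=-w_0\alpha_j$. Then
$$\Phi_{\gamma,a}^{-1}=\Psi_{-\gamma,ap},\qquad T_{w_0}(Y_{j,a})=Y_{\bar j,ap}^{-1}.$$

**(F4) $q$-characters** ([FM], [Ch]). We have $\chi_q(L(m))\in m\,\mathbb Z[A_{j,a}^{-1}]$. If $m$ has weight $\lambda$, then $L(m)_{w\lambda}$ is a line of $\ell$-weight $T_w(m)$. For each $i$, the $q$-character of any finite-dimensional $U$-module is a polynomial in the $Y_{j,a}^{\pm1}$ $(j\ne i)$ and the $Y_{i,aq_i^{-1}}(1+A_{i,a}^{-1})$.

**(F5) The case $w=e$** ([FH15, Thms. 4.8 and 5.9]). Let $V$ be as in Theorem B. On $V_\mu$, the operator $f_{i,m}^{-1}t_{L'(\Psi_{i,1})}$ is a polynomial in $z$ of degree $\langle\lambda-\mu,\omega_i^\vee\rangle$. Its value at $v=0$ is $f_{i,m}^{-1}X_i$. Also, (TQ) holds in $K$ for $w=e$.

**(F6) Lusztig's operators** ([Lu, §§5.2, 5.3, 37.1]). The operator $\mathbf T_j=T''_{j,1}$ on a finite-dimensional module is invertible and sends weight $\mu$ to $s_j\mu$. It and its inverse lie in the image of the algebra generated by $e_j,f_j,k_j^{\pm1}$. It commutes with module maps, and conjugation by it realizes Lusztig's automorphism $T''_{j,1}$ of $U$. On a tensor product it acts as $(\mathbf T_j\otimes\mathbf T_j)\Theta_j$, where $\Theta_j=1+\sum_{n>0}\theta_nf_j^n\otimes e_j^n$ for certain scalars $\theta_n$.

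Finally, (1) and the relation $[h_{i,r},x^\pm_{j,n}]=\pm\frac1r[rC_{ij}]_{q_i}x^\pm_{j,n+r}$ give
$$X_i(z)x^-_{j,n}=(x^-_{j,n}-\delta_{ij}zx^-_{j,n-1})X_i(z),\qquad x^+_{j,n}X_i(z)=X_i(z)(x^+_{j,n}-\delta_{ij}zx^+_{j,n-1}).\tag{2}$$
The pairing $\langle M,m\rangle$ is multiplicative in each variable, and by [FH25, §5.2]
$$\langle\Lambda_{i,b},Y_{j,a}\rangle=\langle\Psi_{i,b},A_{j,a}\rangle=(1-zb/a)^{-\delta_{ij}}.\tag{3}$$

## 3. Proof of Theorem A

### 3.1. An identity in rank one

In this subsection $\mathfrak g=\mathfrak{sl}_2$. Write $k=k_1$, $X=X_1(z)$ and $\varepsilon=q-q^{-1}$. The Chevalley generators are
$$e_1=x_0^+,\quad f_1=x_0^-,\quad e_0=k^{-1}x_1^-,\quad f_0=x^+_{-1}k .$$
Let $\sigma$ be the involution $e_0\leftrightarrow e_1$, $f_0\leftrightarrow f_1$, $k\mapsto k^{-1}$.

By Beck's construction of the Drinfeld generators [Be], $\sigma T''_{1,1}$ fixes $k$ and sends $x_n^\pm$ to $-x^\pm_{n\mp1}$. It therefore fixes every $h_r$. By the same construction, $h_{-r}$ $(r>0)$ is a polynomial in $f_0,f_1$, homogeneous of degree $r$ in each.

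**Lemma 1.** *Define $c_0=1$ and $[n]_qc_n=-\varepsilon q^{3-n}c_{n-1}$. Then*
$$\sigma\big(X_1(zq^2)^{-1}\big)=\sum_{n\ge0}c_nz^nf_1^n\,X_1(z)\,f_0^n .\tag{4}$$

*Proof.* By (2),
$$[e_1,X]=-zXf_0k^{-1},\qquad[e_0,X]=zk^{-1}f_1X .$$
Pass to $X^{-1}$, replace $z$ by $zq^2$, and apply $\sigma$. This shows that the left side of (4) is a solution $Z$ of
$$[e_1,Z]=-zq^4Zf_0k,\qquad[e_0,Z]=zq^2f_1Zk.\tag{5}$$

For the right side, the standard formula for $[e_i,f_i^n]$ gives
$$[e_1,f_1^nXf_0^n]=\frac{[n]_q}{\varepsilon}f_1^{n-1}Xf_0^n\,(q^{n+1}k-q^{-n-1}k^{-1})-zq^{-2n}f_1^nXf_0^{n+1}k^{-1},$$
$$[e_0,f_1^nXf_0^n]=\frac{[n]_q}{\varepsilon}f_1^nXf_0^{n-1}(q^{1-n}k^{-1}-q^{n-1}k)+zq^{2-2n}f_1^{n+1}Xf_0^nk^{-1}.$$
Multiply by $c_nz^n$ and sum over $n$. By the recursion for $c_n$, the terms containing $k^{-1}$ cancel, and the terms containing $k$ give (5).

Both sides of (4) have constant term 1. If they differ, then by (5) the first nonzero coefficient of their difference commutes with $e_0$ and $e_1$. This coefficient is a homogeneous polynomial of positive degree in $f_0,f_1$. Such an element is zero, by nondegeneracy of the Drinfeld pairing (see [Lu, 1.2.15 and 3.1.6] and [Da]). ∎

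On a finite-dimensional module the sum in (4) is finite. Its left side equals $T''_{1,1}(X_1(zq^2)^{-1})$, so (F6) gives
$$X_1(zq^2)^{-1}=\sum_nc_nz^n\,\mathbf T_1^{-1}f_1^n\,X_1(z)\,f_0^n\mathbf T_1.\tag{6}$$

### 3.2. One reflection

Call $M\in\mathcal M$ *$j$-positive* if every $\Psi_{j,b}$ has non-negative exponent in $M$.

**Lemma 2.** *If $M$ is $j$-positive, then $X_{T_jM}(z)\in\mathcal A[z]X_M(z)\mathcal A[z]$.*

*Proof.* The generators $x^\pm_{j,n},h_{j,r},k_j^{\pm1}$ make $V$ a $U_{q_j}(\widehat{\mathfrak{sl}}_2)$-module. Let $\mathcal A_j=\mathcal A_j^-\mathcal A_j^0\mathcal A_j^+$ be the image of this algebra, with its Drinfeld triangular decomposition. Let $\xi(z)$ be the image of its series $X_1(z)$.

For $F\in\mathcal A_j[[z]]$, let $J(F)$ be the set of finite sums $\sum a_lFb_l$ with $a_l,b_l\in\mathcal A_j[z]$. Suppose $F$ and $F'$ are products of series $\xi(zb)$. By (2) in rank one,
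$$F\mathcal A_j^-\subset\mathcal A_j^-[z]F,\qquad\mathcal A_j^+F'\subset F'\mathcal A_j^+[z].$$
Since $F$ and $F'$ commute with $\mathcal A_j^0$, we get $F\mathcal A_jF'\subset J(FF')$. Hence
$$J(F)J(F')\subset J(FF').\tag{7}$$

Let $\prod_l\Psi_{j,b_l}$ be the part of $M$ with index $j$. Write $X_M(z)=C(z)\prod_l\xi(zb_l)$. By (2), $C(z)$ commutes with $\mathcal A_j$. By (1), $X_{\Lambda_{j,1}}(z)=\xi(zq_j)\xi(zq_j^{-1})$, so
$$X_{T_jM}(z)=C(z)\prod_l\xi(zb_lq_j^2)^{-1}.$$
By (6) and (7), the last product lies in $J(\prod_l\xi(zb_l))$. Multiplying by $C(z)$ proves the lemma. ∎

### 3.3. Positivity along reduced words

The next lemma is a form of the dominance property of Chari's action [Ch]. We prove it by the usual reduction to rank two for Coxeter groups.

**Lemma 3.** *If $\ell(s_jw)>\ell(w)$, then $T_w(\Psi_{i,1})$ is $j$-positive for every $i$.*

*Proof.* Write the group generated by the $\Psi_{k,q^n}$ additively. It is a free $\mathbb Z[x^{\pm1}]$-module, with $x^n\Psi_{k,1}=\Psi_{k,q^n}$. Let $p_k$ $(k\in I)$ be the coordinate functionals, and put $x_k=x^{d_k}$. Then
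$$p_kT_k=-x_k^2p_k,\qquad p_jT_k=p_j+x_k[-C_{kj}]_{x_k}\,p_k\quad(j\ne k).$$
We show by induction on $\ell(w)$ that $\ell(s_jw)>\ell(w)$ implies $p_jT_w\in\sum_k\mathbb N[x^{\pm1}]p_k$.

First let $w=s_ks_js_k\cdots$ be an element of $\langle s_j,s_k\rangle$ other than the longest one. Put
$$a=x_k[-C_{kj}]_{x_k},\qquad b=x_j[-C_{jk}]_{x_j},\qquad D=ab-x_j^2-x_k^2 .$$
For lengths $1,2,3$, the coefficients of $(p_j,p_k)$ in $p_jT_w$ are
$$(1,a),\qquad(ab-x_j^2,\,a),\qquad(ab-x_j^2,\,aD).$$

- In type $A_1\times A_1$ the length is at most 1.
- In type $A_2$ the length is at most 2, and $ab=x_j^2$.
- In type $B_2$ the length is at most 3, and $ab=x_j^2+x_k^2$.
- In type $G_2$ the length is at most 5. Here $ab=x_j^2+x_k^2+x^4$ and $x_j^2x_k^2=x^8$. Lengths 4 and 5 give $(x^4x_k^2,\,ax^4)$ and $(x^4x_k^2,\,0)$.

In each case the coefficients lie in $\mathbb N[x^{\pm1}]$.

For general $w\ne e$, choose $k$ with $\ell(s_kw)<\ell(w)$. Write $w=w''w'$, with $w''\in\langle s_j,s_k\rangle$ and $w'$ of minimal length in its coset. Then $w''\ne e$ is of the form just treated. So $p_jT_w$ is an $\mathbb N[x^{\pm1}]$-combination of $p_jT_{w'}$ and $p_kT_{w'}$, and the induction hypothesis applies to both. ∎

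Theorem A follows from Lemmas 2 and 3 by induction on $\ell(w)$. By (F5), $f_{i,m}^{-1}X_i$ is polynomial on any $V$ as in Theorem B. So **Theorem B(1)** follows as well.

## 4. From the $X$-series to the $L$-operator

Drinfeld–Cartan series have been used to control poles and polynomiality in [GW], [HZ] and [Zh]. We need the following criterion, which holds for an arbitrary scalar factor.

**Proposition 4.** *Let $M\in\mathcal M$ and $H=L'(M)$. Let $V$ be any finite-dimensional $U$-module and $g\in\mathbb C[[z]]$. Then $g\mathcal L_{H,V}\in\operatorname{End}(H\otimes V)[z]$ if and only if $gX_M\in\operatorname{End}(V)[z]$.*

*Proof.* Let $H[r]$ be the sum of the weight spaces of height $r$, so that $H[0]=\mathbb C\zeta$ is the lowest weight line. By (F2), the block of $\mathcal L=\mathcal L_{H,V}$ from $H[0]\otimes V$ to itself is $X_M(z)$. This proves "only if".

For the converse we use three observations.

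**(a)** If $x\in B^-$ has weight $-\beta$, then $\Delta^{op}(x)-x\otimes1$ is a sum of terms whose first factor has weight $>-\beta$.

**(b)** If $y\in B^+$ has weight $\beta$, then $\Delta(y)-y\otimes1$ is a sum of terms whose first factor has weight $<\beta$.

These two properties hold for $f_j$ and $e_j$ respectively. They are preserved by products and, by (F1), by commutators with $h_{j,\pm1}$. So they hold on all of $U^-$ and $U^+$.

**(c)** If $r>0$, no nonzero vector of $H[r]$ is killed by all elements of $B^-$ of negative weight.

Indeed, by $B=B^+B^0B^-$, such a vector would generate a proper submodule.

Put $\Delta_z=(\tau_z\otimes1)\Delta$ and $\Delta^{op}_z=(\tau_z\otimes1)\Delta^{op}$. For $x\in B$ these are polynomial in $z$, and
$$\mathcal L\,\Delta_z(x)=\Delta_z^{op}(x)\,\mathcal L.\tag{8}$$
The operator $g\mathcal L$ preserves each finite-dimensional weight space $(H\otimes V)_\nu$. Let $\bar{\mathcal L}_\nu$ be its matrix there, with entries reduced to $\mathbb C((z))/\mathbb C[z^{\pm1}]$. Note that $z$ acts invertibly on this quotient.

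Suppose some $\bar{\mathcal L}_\nu$ is nonzero, and choose such a $\nu$ of minimal height. By (8) and minimality,
$$\Delta_z^{op}(x)\,\bar{\mathcal L}_\nu=0,\qquad\bar{\mathcal L}_\nu\,\Delta_z(y)=0\tag{9}$$
for all $x\in B^-$ of weight $-\beta$ and $y\in B^+$ of weight $\beta$, where $\beta\neq0$. We take $x$ and $y$ homogeneous for the loop grading. Let $\bar{\mathcal L}^{r,s}$ be the block of $\bar{\mathcal L}_\nu$ from $H[s]\otimes V$ to $H[r]\otimes V$.

Choose $r$ minimal such that some $\bar{\mathcal L}^{r,s}$ is nonzero. Take the component of the first equation of (9) in $H[r-\operatorname{ht}\beta]\otimes V$. By (a) and minimality of $r$, it says that $(x\otimes1)\bar{\mathcal L}^{r,s}=0$. By (c), $r=0$.

Now choose $s$ minimal with $\bar{\mathcal L}^{0,s}\ne0$. Restrict the second equation of (9) to $H[s-\operatorname{ht}\beta]\otimes V$ and project to $H[0]\otimes V$. By (b) and minimality of $s$, we get $\bar{\mathcal L}^{0,s}(y\otimes1)=0$. Since $H=B^+\zeta$, this forces $s=0$.

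Thus $\bar{\mathcal L}^{0,0}\ne0$, which contradicts polynomiality of $gX_M$. So every entry of $g\mathcal L$ is a Laurent polynomial. Being a power series, it is a polynomial.

It remains to bound the degrees uniformly. Let $d$ bound the degree of $g\mathcal L$ on the finite-dimensional space $\zeta\otimes V$. For $y\in B$ of loop degree $n$, we have in Sweedler notation
$$z^ny\otimes1=\sum\Delta_z(y_{(1)})\,(1\otimes S(y_{(2)})).$$
Hence, for $\eta\in V$, equation (8) gives
$$z^n\,g\mathcal L(y\zeta\otimes\eta)=\sum\Delta_z^{op}(y_{(1)})\;g\mathcal L(\zeta\otimes S(y_{(2)})\eta).$$
The right side has degree at most $n+d$. So $g\mathcal L$ has degree at most $d$ on all of $H\otimes V$. ∎

Proposition 4 and Theorem B(1) give **Theorem B(2)**.

## 5. The exact degree

Let $\mathcal G\subset\mathcal M$ be the subgroup generated by the $[-\alpha_j]A_{j,a}$.

**Lemma 5.** *Every $\ell$-weight of $L'(M)$ has the form $[\beta]MG$ with $\beta\in Q_+$ and $G\in\mathcal G$.*

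*Proof.* Let $H=L'(M)$. Let $\mathcal X\subset\operatorname{Hom}(H_\beta,H_{\beta+\alpha_j})$ be the finite-dimensional span of the $x^+_{j,n}$ with $n\ge0$. The operator $\Sigma=[2]_{q_j}^{-1}\operatorname{ad}h_{j,1}$ on $\mathcal X$ sends $x^+_{j,n}$ to $x^+_{j,n+1}$. For $r>0$ we have $\operatorname{ad}h_{k,r}=\frac1r[rC_{kj}]_{q_k}\Sigma^r$ on $\mathcal X$.

So the $\ell$-weights of $\mathcal X$ are the $A_{j,a}$ for the nonzero eigenvalues $a$ of $\Sigma$, and $[\alpha_j]$ for the eigenvalue 0. The evaluation map $\mathcal X\otimes H_\beta\to H_{\beta+\alpha_j}$ is equivariant for the $h_{k,r}$. By (F1), the images of these maps span all weight spaces except the lowest. Induction on the height finishes the proof. ∎

**Proof of Theorem B(3).** Each $[L'(M)]$ is invertible in $K^*$, because $[L'(M)][L'(M^{-1})]$ is 1 plus terms of positive weight. For $M=\prod\Psi_{j,b}^{n_{j,b}}$ put $R_M=\prod[L'(\Psi_{j,b})]^{n_{j,b}}$.

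By Lemma 5, both $\chi_q(R_M)$ and $\chi_q(L'(M))$ equal $M$ plus a combination of terms $[\beta]MG$ with $\beta>0$ and $G\in\mathcal G$. Let $\Phi=\Phi_{\gamma,1}$. Eliminating terms in order of height, we obtain
$$[H]=R_\Phi\Big(1+\sum_{\beta>0}\sum_{G\in\mathcal G}c_{\beta,G}[\beta]R_G\Big),\tag{10}$$
with finitely many terms for each $\beta$.

Define a homomorphism $\deg$ from $\mathcal M$ to the coweight lattice by $\deg\Psi_{j,b}=\omega_j^\vee$. Then $\deg\Lambda_{j,b}=\alpha_j^\vee$. Hence $\deg$ vanishes on $\mathcal G$, and $\deg\Phi=w\omega_i^\vee$.

Let $\mathfrak o\subset\mathbb C(z)$ be the ring of functions regular at $0$ and $\infty$. Put $\mathcal S=(\operatorname{End}(V_\mu)\otimes\mathfrak o)[[v]]$. We claim that on $V_\mu$,
$$t_{R_M}\in\langle M,m\rangle\,(1-z)^{\langle\lambda-\mu,\deg M\rangle}\,\mathcal S^\times.\tag{11}$$
By multiplicativity it suffices to take $M=\Psi_{j,b}$. Put $n=\langle\lambda-\mu,\omega_j^\vee\rangle$. By (F5), $(1-z)^{-n}\langle M,m\rangle^{-1}t_{R_M}$ lies in $\mathcal S$. By (F4) and (3), each of its eigenvalues at $v=0$ has the form $(1-z)^{-n}\prod_{l=1}^n(1-zb/a_l)$. Its determinant at $v=0$ therefore lies in $\mathfrak o^\times$, so it is a unit of $\mathcal S$. This proves (11).

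By (3), $\langle\Lambda_{j,b},m\rangle\in(1-z)^{-\langle\lambda,\alpha_j^\vee\rangle}\mathfrak o^\times$. Together with (11), this gives $t_{R_G}\in\mathcal S^\times$ for $G\in\mathcal G$. So the bracket in (10) has transfer matrix in $\mathcal S^\times$.

Since $\Phi/\Psi_{i,1}$ is a Laurent monomial in the $\Lambda_{j,b}$, we also get
$$\langle\Phi,m\rangle/f_{i,m}\in(1-z)^{\langle\lambda,\,\omega_i^\vee-w\omega_i^\vee\rangle}\,\mathfrak o^\times .$$
Combining this with (10) and (11),
$$f_{i,m}^{-1}t_H\in(1-z)^d\,\mathcal S^\times,\qquad d=\langle\lambda,\omega_i^\vee\rangle-\langle\mu,w\omega_i^\vee\rangle=\langle w\lambda-\mu,w\omega_i^\vee\rangle.$$
By Theorem B(2) the left side is a polynomial in $z$, so its degree is at most $d$. Up to sign, its coefficient of $z^d$ is the value at $z=\infty$ of a unit of $\mathcal S$. That coefficient is therefore invertible. ∎

**Proof of Theorem B(4).** By (F3), $L'(\Phi_{\gamma,1})^*\cong L(\Psi_{-\gamma,p})$, and $-\gamma=ww_0\,\omega_{\bar i}$. Since $(S\otimes S)\mathcal R=\mathcal R$, the operator $\mathcal L_{H^*,V^*}$ is the transpose of $\mathcal L_{H,V}$. So $t_{H^*}(z,u)$ on $(V^*)_{-\mu}$ is the transpose of $t_H(z,u^{-1})$ on $V_\mu$.

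As $V$ runs over all tensor products of simple modules, so does $V^*$. Its highest weight is $-w_0\lambda$. By (F3), its highest monomial $m^*$ is obtained from $m$ by $Y_{j,a}\mapsto Y_{\bar j,ap}$. Hence $f_{\bar i,m^*}(zp)=f_{i,m}(z)$. Finally, $d$ is unchanged under $(\lambda,\mu,w,i)\mapsto(-w_0\lambda,-\mu,ww_0,\bar i)$. ∎

## 6. Proof of Theorem C

We work first in $K^*$. The Baxter operators attached to $w$ have degree zero on extremal vectors of weight $w\lambda$. We show that these vectors detect all relations in $K^*$.

Let $\mathbb F$ be the fraction field of the domain of series $\sum c_\beta u^\beta$ supported on finitely many translates of $Q_+$. For a dominant monomial $m$ of weight $\lambda$, let
$$\operatorname{ev}_{w,m}:K^*\to\mathbb F[[z]]$$
be the ring homomorphism giving the eigenvalue of the transfer matrix on the line $L(m)_{w\lambda}$. By (F2), every $\operatorname{ev}_{w,m}(\mathbf Q_{\gamma,a})$ has constant term 1. Theorem B(3) with $\mu=w\lambda$ therefore gives
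$$\operatorname{ev}_{w,m}(\mathbf Q_{w\omega_j,a})=f_{j,m}(za).\tag{12}$$

**Lemma 6.** *Fix $w$. If $c\in K^*$ and $\operatorname{ev}_{w,m}(c)=0$ for all dominant $m$, then $c=0$.*

*Proof.* Suppose $c=\sum c_{\beta,M}[\beta][L'(M)]\neq0$. Choose $\beta$ of minimal height such that some $c_{\beta,M}\ne0$. By (F2) and (F4), the coefficient of $u^\beta$ in $\operatorname{ev}_{w,m}(c)$ is
$$q^{-(\beta,w\lambda)}\sum_Mc_{\beta,M}\langle M,T_wm\rangle .$$
Each map $m\mapsto\langle M,T_wm\rangle$ is a character of the monoid of dominant monomials, with values in $\mathbb C((z))^\times$.

These characters are distinct. Indeed, dominant monomials generate the group of all monomials, $T_w$ is an automorphism of that group, and by (3) the values $\langle M,A_{j,1}\rangle$ determine $M$. Linear independence of characters now gives $c_{\beta,M}=0$ for all $M$, a contradiction. ∎

**Proof of (TQ) in $K^*$.** Let $V=L(m)$. For $\mu\in W\lambda$, let $D_\mu\in\operatorname{End}(E)[[z]]$ be the block of $\mathcal L=\mathcal L_{E,V}$ from $E\otimes V_\mu$ to itself. The operator $\mathcal L$ intertwines $\Delta$ and $\Delta^{op}$ on $U_q(\mathfrak g)$, so (F6) gives
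$$\mathcal L\,(\mathbf T_j\otimes\mathbf T_j)\,\Theta_j=(\mathbf T_j\otimes\mathbf T_j)\,\Theta_j^{21}\,\mathcal L .$$

Suppose $\langle\mu,\alpha_j^\vee\rangle\ge0$. For $n>0$ the weight $\mu+n\alpha_j$ is longer than $\lambda$, so $V_{\mu+n\alpha_j}=0$. Thus $\Theta_j$ is the identity on $E\otimes V_\mu$, and $\Theta_j^{21}$ does not change components in $E\otimes V_\mu$. Taking the block from $E\otimes V_\mu$ to $E\otimes V_{s_j\mu}$, we get
$$D_{s_j\mu}\mathbf T_j=\mathbf T_jD_\mu .$$
It follows that $\operatorname{tr}(D_{w\lambda}|E_{w\nu})=\operatorname{tr}(D_\lambda|E_\nu)$ for all $w$ and $\nu$.

Write $\chi_q(E)=\sum n_{\nu,M}[\nu]M$. By (F2), only $\mathcal R^0\mathcal R^\infty$ contributes to $D_\lambda$. Hence
$$\operatorname{ev}_{w,m}[E]=\sum_{\nu,M}n_{\nu,M}\,u^{w\nu}q^{-(\nu,\lambda)}\langle M,m\rangle .$$
By (12), the right side equals $\operatorname{ev}_{w,m}(\pi_w(\chi_q(E)))$. Lemma 6 finishes the proof. ∎

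The next lemma is the computation underlying the Weyl group symmetry of $q$-characters in [FH22, FH24].

**Lemma 7.** *Fix $i$ and put $t=q_i$. Let $\pi,\pi'$ be homomorphisms from the group of $\ell$-weights $[\beta]M$ to the units of a commutative ring. Assume that $\pi'[\beta]=\pi[s_i\beta]$, and that $\pi'(\Psi_{j,a})=\pi(\Psi_{j,a})$ for $j\ne i$. Put $F_a=\pi(\Psi_{i,a})$, $G_a=\pi'(\Psi_{i,a})$ and $\kappa=\pi[\alpha_i]$. Assume that for all $a$,*
$$F_{at}G_{at^{-1}}-\kappa F_{at^{-1}}G_{at}=(1-\kappa)\,\pi(N_{i,a}).\tag{13}$$
*Then $\pi(\chi_q(E))=\pi'(\chi_q(E))$ for every finite-dimensional $U$-module $E$.*

*Proof.* The two maps agree on the $Y_{j,a}$ with $j\ne i$. By (F4) it remains to compare them on $Y_{i,at^{-1}}(1+A_{i,a}^{-1})$. Put $N_\pm=\pi(N_{i,at^{\pm1}})$. The two images are $\pi[\omega_i]$ times
$$\frac{F_{at^{-2}}N_++\kappa^{-1}F_{at^2}N_-}{F_aN_+}\qquad\text{and}\qquad\frac{\kappa^{-1}G_{at^{-2}}N_++G_{at^2}N_-}{G_aN_+}.$$
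The difference of these fractions, multiplied by $\kappa F_aG_aN_+$, is
$$N_-(F_{at^2}G_a-\kappa F_aG_{at^2})-N_+(F_aG_{at^{-2}}-\kappa F_{at^{-2}}G_a).$$
This vanishes by (13). ∎

**Proof of (QQ) in $K^*$.** Fix $w$, $i$ and a dominant $m$. Put $\pi=\operatorname{ev}_{w,m}\circ\pi_w$, $\kappa=\pi[\alpha_i]$ and $t=q_i$. By (12), $\pi(\Psi_{j,a})=f_{j,m}(za)$.

For $g\in1+z\mathbb F[[z]]$, define $\pi^g$ by
$$[\beta]\mapsto\pi[s_i\beta],\qquad\Psi_{i,a}\mapsto g(za),\qquad\Psi_{j,a}\mapsto f_{j,m}(za)\quad(j\ne i).$$
Let $g_1=\operatorname{ev}_{w,m}(\mathbf Q_{ws_i\omega_i,1})$, so that $\pi^{g_1}=\operatorname{ev}_{w,m}\circ\pi_{ws_i}$. Let $g_0\in1+z\mathbb F[[z]]$ be the solution of
$$f_{i,m}(zt)\,g_0(zt^{-1})-\kappa f_{i,m}(zt^{-1})\,g_0(zt)=(1-\kappa)\langle N_{i,1},m\rangle.\tag{14}$$
It exists and is unique because $\kappa\notin\mathbb C$, so that $t^{-n}-\kappa t^n\neq0$ for every $n$.

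Take $E=L(Y_{i,1})$. By (TQ) for $ws_i$ and for $w$, and then by Lemma 7,
$$\pi^{g_1}(\chi_q(E))=\pi(\chi_q(E))=\pi^{g_0}(\chi_q(E)).$$
Suppose $g_1/g_0=1+cz^n+\cdots$ with $c\ne0$. Comparing coefficients of $z^n$ gives
$$c\,(t^{-n}-t^n)\sum_{m'}\pi[s_i\operatorname{wt}m']\sum_au_{i,a}(m')\,a^n=0 .$$
Here $m'$ runs over the monomials of $\chi_q(E)$ with multiplicity, and $u_{i,a}(m')$ is the exponent of $Y_{i,a}$ in $m'$.

The elements $\pi[\beta]$ are linearly independent over $\mathbb C$. The only monomial of weight $\omega_i$ is $Y_{i,1}$, and its inner sum is 1. This is a contradiction, so $g_1=g_0$.

By (14), the relation (QQ) holds after applying $\operatorname{ev}_{w,m}$, for every $m$. Lemma 6 finishes the proof. ∎

**Proof of Theorem C in $K$.** By (F3), duality sends $[\beta]$ to $[-\beta]$, and it sends $\mathbf Q_{\gamma,a}\in K^*$ to $\mathbf Q_{-\gamma,ap}\in K$. So it turns (QQ) for $(w,i,a)$ in $K^*$ into (QQ) for $(ww_0,\bar i,ap)$ in $K$.

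In $K$, the relation (QQ) is hypothesis (13) for the pair $(\pi_w,\pi_{ws_i})$. By Lemma 7, $\pi_w(\chi_q(E))$ is independent of $w$. For $w=e$ it equals $[E]$ by (F5). ∎
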